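\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

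\title[Flexibility of high-codimensional minimizers]{Flexibility of high-codimensional minimizers for integrands close to area}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
F.-H. Lin asked whether an area-minimizing current that lies in a thin slab, and projects with a given multiplicity, has bounded interior mass. This is now known to be true. We show that it is false for elliptic integrands in every dimension $n\geq2$ and codimension $k\geq4$, even for real-analytic integrands arbitrarily close to area. The mass can be exponentially large in the inverse height, and this is the exact threshold. The examples come from an $h$-principle: for such integrands, every continuous disc in $\R^6$ is, up to reparametrization, a uniform limit of minimizing discs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An \emph{integrand} in $\R^{n+k}$ is a positive continuous function $\Phi$ on the set of unit simple $n$-vectors. It assigns to an integer rectifiable $n$-current $T$ the energy
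\begin{align}
\mathbf\Phi(T)=\int\Phi(\vec T)\,d\|T\|,
\end{align}
which is the mass $\M(T)$ when $\Phi\equiv1$. We write points as $(x,y)\in\R^n\times\R^k$ and set $\p(x,y)=x$, $D_r=\{|x|<r\}\subset\R^n$ and $\Cyl_r=D_r\times\R^k$.

The regularity theorems of Almgren \cite{Almgren} and Federer \cite[5.3.14]{Federer} for minimizers of elliptic integrands take control of the mass as an input. In applications one often controls only the support and a topological degree, as in the following setting.

\begin{assumption}\label{assmp}
$T$ is a $\Phi$-minimizing integral $n$-current in $\R^{n+k}$ with
\begin{align}
(\partial T)\res\Cyl_1=0,\qquad \p_\#T=Q\cur{D_1},\qquad \supp T\subset\overline{\Cyl_1}\cap\{|y|\leq\delta\}.
\end{align}
\end{assumption}

For $\Phi\equiv1$ and indecomposable $T$, Lin \cite[Problem 1]{Lin} asked whether $\M(T\res\Cyl_{1/2})\leq C(Q,n,k)$ once $\delta$ is small. Developing a comparison argument from \cite{Lin}, Jiang and Xie \cite[Lemma 3.1]{JX1} proved an estimate of the form
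\begin{align}\label{eq-JX}
\M(T\res\Cyl_{1/2})\leq e^{-c/\delta}\,\M(T\res\Cyl_1)+C|Q|.
\end{align}
This gives the bound as long as the total mass is at most $e^{c/\delta}$. Colding and Minicozzi \cite{CM} then proved that stationary varifolds in a thin slab are volume doubling. Jiang and Xie \cite{JX2} combined the two results and answered Lin's question affirmatively.

The proof of \eqref{eq-JX} works for every integrand; see Lemma \ref{lem-squash}. The doubling theorem rests on a maximum principle, and for anisotropic energies the corresponding tools are available for hypersurfaces. Solomon and White \cite{SW} constructed the barriers in that case. De Philippis, De Rosa and Hirsch \cite{DDH} used them to extend White's area blow-up theorem \cite{White} to elliptic integrands in codimension one, and remarked that the construction seems to be confined to that codimension. To our knowledge, it has remained open whether Lin's bound or White's theorem holds in high codimension for elliptic integrands, even for small perturbations of area.

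We show that both fail for the following kind of perturbation.

\begin{definition}
A \emph{deformation of area} is a family $\Phi_\epsilon=(1+\epsilon\pi_\epsilon)^{1/2}$, where $\pi_\epsilon$ is an even polynomial on $\Lambda_n\R^{n+k}$ whose coefficients are polynomials in $\epsilon$.
\end{definition}

For small $\epsilon$, the integrand $\Phi_\epsilon$ is even and real-analytic, and $\Phi_\epsilon\to1$ smoothly on the unit sphere of $\Lambda_n\R^{n+k}$ as $\epsilon\to0$. Its one-homogeneous extension is therefore a uniformly convex norm, and $\Phi_\epsilon$ is elliptic by \cite[5.1.2]{Federer}.

\begin{theorem}[Exponential growth in a slab]\label{thm-slab}
Let $n\geq2$ and $k\geq4$. There is a deformation of area $\Phi_\epsilon$ in $\R^{n+k}$ with the following property. For every sufficiently small $\epsilon>0$, there is a $\Phi_\epsilon$-minimizing locally integral $n$-current $T$ with
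\begin{align}
\partial T=0,\qquad \p_\#T=\cur{\R^n},\qquad \supp T\subset\{|y|\leq1\},
\end{align}
and a constant $C$ such that
\begin{align}\label{eq-growth}
|D_1|\,e^{(R-1)/2}\leq\M(T\res\Cyl_R)\leq e^{CR}\qquad\text{for all }R\geq1.
\end{align}
If $k\geq6$, then $T$ can be taken to be a properly embedded real-analytic submanifold diffeomorphic to $\R^n$, with multiplicity one.
\end{theorem}

Dilate $T$ by $\delta$ and restrict it to $\Cyl_1$. For almost every small $\delta$, the resulting current $T_\delta$ satisfies Assumption \ref{assmp} with $Q=1$, and
\begin{align}
e^{1/(5\delta)}\leq\M(T_\delta\res\Cyl_{1/2})\leq\M(T_\delta)\leq e^{C/\delta}.
\end{align}
So Lin's bound fails for $\Phi_\epsilon$. Moreover, \eqref{eq-JX} is optimal for elliptic integrands: the factor $e^{-c/\delta}$ cannot be replaced by $e^{-\varphi(\delta)}$ with $\delta\varphi(\delta)\to\infty$. For $k\geq6$ the examples can be taken indecomposable; see Remark \ref{rem-indec}.

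Theorem \ref{thm-slab} is a consequence of a general flexibility result. Let $\D\subset\C$ be the unit disc. We call a $C^1$ map $f$ on $\D$ \emph{$\Phi$-minimizing} if the current $f_\#\cur{\{|\zeta|<r\}}$ is $\Phi$-minimizing for every $r<1$. A \emph{radial homeomorphism} $\psi:\D\to\R^2$ is one of the form $\psi(r\vartheta)=t(r)\vartheta$ for $|\vartheta|=1$, with $t$ increasing and $t(0)=0$.

\begin{theorem}[Approximation Theorem]\label{thm-approx}
Let $n=2$ and $m\geq3$. There is a deformation of area $\Phi_\epsilon$ in $\R^{2m}$ such that the following holds for every sufficiently small $\epsilon>0$. Given continuous maps $g:\R^2\to\R^{2m}$ and $\delta:\R^2\to(0,\infty)$, there are a radial homeomorphism $\psi:\D\to\R^2$ and a weakly conformal $\Phi_\epsilon$-minimizing map $f\in C^{1,1/2}_{\rm loc}(\D,\R^{2m})$ with
\begin{align}
|f-g\circ\psi|<\delta\circ\psi\qquad\text{in }\D.
\end{align}
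The map $f$ is a real-analytic immersion wherever $df\neq0$.
\end{theorem}

It is classical that elliptic systems need not satisfy a maximum principle. Theorem \ref{thm-approx} says much more: no restriction at all on the position of a minimizer survives. The maps $f$ are absolute minimizers among all integral currents. In this they differ from the Lipschitz critical points obtained by convex integration in \cite{MS}.

Here are three further consequences. Each is impossible for $\Phi\equiv1$.

\begin{corollary}\label{cor}
Let $n=2$. There are deformations of area in $\R^6$ and in $\R^8$ such that the following hold for every sufficiently small $\epsilon>0$.
\begin{enumerate}
\item There is a $\Phi_\epsilon$-minimizing locally integral current in $\R^6\setminus\{0\}$ that has no boundary there, has bounded support, and has infinite mass.
\item There are maps $u\in C(\overline\D,\R^6)$, real-analytic in $\D$, with $u=0$ on $\partial\D$ and $|u(0)|$ arbitrarily large, whose graphs over $\D$ are $\Phi_\epsilon$-minimizing.
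\item There are properly embedded real-analytic $\Phi_\epsilon$-minimizing open discs $\Sigma_j\subset\R^8$ whose area blow-up set
\[
\bigl\{z:\ \limsup_{j\to\infty}\operatorname{Area}(\Sigma_j\cap B(z,r))=\infty\ \text{ for all }r>0\bigr\}
\]
is a closed half-line.
\end{enumerate}
\end{corollary}

Our integrands are explicit; see \eqref{eq-Phi}. They are calibrated, in the sense of Harvey and Lawson \cite{HL}, by the K\"ahler form of $\C^m$. The calibrated surfaces that we use solve a nonlinear Cauchy--Riemann system
\begin{align}\label{eq-CR}
\db f=H(\partial f),
\end{align}
of the kind considered by Gromov \cite{Gromov}. The main observation is that, for a suitable nonlinear $H$ of size $\epsilon$, a holomorphic disc lying in a complex hyperplane is pushed off that hyperplane at first order in $\epsilon$. Its whole boundary can be moved to one side of its center. Attaching such discs repeatedly along the boundary of a solution lets us steer the boundary along arbitrary paths.

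The attaching procedure is the approximate Riemann--Hilbert method of complex analysis; see Forstneri\v c and Globevnik \cite{FG} and Alarc\'on and Forstneri\v c \cite{AF}. For almost complex versions, see Rosay \cite{Rosay} and Coupet, Sukhov and Tumanov \cite{CST}. The iteration with rapidly increasing frequencies follows the pattern of Nash \cite{Nash}. We carry out each step with a fixed frequency ratio, and this gives the upper bound in \eqref{eq-growth}.

Some cases are not covered. We do not treat codimensions two and three, and for $k=4,5$ we do not exclude branch points. The currents in Theorem \ref{thm-slab} are not claimed to be graphs over $\R^n$.

Section \ref{sec-pre} contains conventions and a weighted estimate for $\db$. In Section \ref{sec-system} we define the integrands and derive \eqref{eq-CR}. The model discs are constructed in Section \ref{sec-discs}. Theorem \ref{thm-approx} is proved in Section \ref{sec-approx}, and Theorem \ref{thm-slab} and Corollary \ref{cor} in Section \ref{sec-mass}.

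\section{Preliminary}\label{sec-pre}

A locally integral current $T$ in an open set $U\subset\R^{n+k}$ is \emph{$\Phi$-minimizing} if
\begin{align}
\mathbf\Phi(T\res B)\leq\mathbf\Phi(T\res B+Z)
\end{align}
for every Borel set $B\Subset U$ and every compactly supported integral cycle $Z$ in $\R^{n+k}$. Let $\Omega$ be a constant $n$-form with $\Omega\leq\Phi$ on unit simple $n$-vectors. We say that $T$ is \emph{calibrated} by $\Omega$ if $\Omega(\vec T)=\Phi(\vec T)$ holds $\|T\|$-almost everywhere. Such a current is $\Phi$-minimizing, because $Z(\Omega)=0$.

The Hermitian product $\langle\cdot,\cdot\rangle$ of $\C^m$ is linear in the first variable, and $\omega(v_1,v_2)=\re\langle iv_1,v_2\rangle$ is the K\"ahler form. We write $\partial=\partial/\partial\zeta$ and $\db=\partial/\partial\bar\zeta$.

For $\zeta\in\overline\D$ and an integer $\lambda\geq1$, put
\begin{align}
d(\zeta)=1-|\zeta|,\qquad \ell_\lambda=d+\lambda^{-1},\qquad U_\lambda(\zeta)=\D\cap B\bigl(\zeta,\tfrac12\ell_\lambda(\zeta)\bigr).
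\end{align}
The function $\ell_\lambda$ is $1$-Lipschitz, and the area of $U_\lambda(\zeta)$ is comparable to $\ell_\lambda(\zeta)^2$. For $u\in L^4(\D)$ and $f\in W^{1,4}(\D)$, scalar or $\C^m$-valued, define
\begin{align}
\|u\|_\lambda=\sup_\zeta\,\lambda^{1/2}\ell_\lambda(\zeta)\,\|u\|_{L^4(U_\lambda(\zeta))},\qquad
[f]_\lambda=\sup_\zeta\,\lambda^{-1/2}\|\nabla f\|_{L^4(U_\lambda(\zeta))}.
\end{align}
For fixed $\lambda$, the norm $\|\cdot\|_\lambda$ is equivalent to that of $L^4(\D)$. Directly from the definitions,
\begin{align}\label{eq-basic}
[f]_\lambda\leq\|\nabla f\|_\lambda,\qquad
[f]_\lambda\leq C\lambda^{-1/2}\Lip f,\qquad
[f]_\mu\leq(\lambda/\mu)^{1/2}[f]_\lambda\quad(\mu\geq\lambda).
\end{align}
Morrey's inequality on the convex sets $\D\cap B(z,1/(2\lambda))$ gives
\begin{align}\label{eq-Morrey}
|f(\zeta)-f(\zeta')|\leq C[f]_\lambda\qquad\text{for }\zeta,\zeta'\in\overline\D,\ |\zeta-\zeta'|\leq\lambda^{-1}.
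\end{align}

We solve $\db$ with the standard weighted Cauchy operator
\begin{align}
Pu(\zeta)=\frac1\pi\int_\D\mathcal K(\zeta,w)u(w)\,dA(w),\qquad
\mathcal K=\frac1{\zeta-w}+\frac{\bar w}{1-\zeta\bar w}=\frac{1-|w|^2}{(\zeta-w)(1-\zeta\bar w)}.
\end{align}
Then $\db Pu=u$. The derivative $Su=\partial Pu$ is the sum of the Beurling transform of $u$ and the Bergman projection of $\bar w^2u$. These operators are bounded on $L^4$; see \cite[Chapter 4]{AIM} and \cite[Chapter 4]{Zhu}. Hence $P:L^4(\D)\to W^{1,4}(\D)$ is bounded. Since $|1-\zeta\bar w|\geq\max\{|\zeta-w|,d(w)\}$, we have
\begin{align}\label{eq-kernel}
|\mathcal K|\leq\frac2{|\zeta-w|},\qquad
|\mathcal K|\leq\frac{2d(w)}{|\zeta-w|^2},\qquad
|\partial_\zeta\mathcal K|\leq\frac{4d(w)}{|\zeta-w|^3}.
\end{align}

\begin{lemma}\label{lem-P}
There is $C_0=C_0(m)\geq1$ such that, for all $\lambda$ and $u$,
\begin{align}
\|Su\|_\lambda\leq C_0\|u\|_\lambda,\qquad |Pu|\leq C_0(1+\lambda d)^{-1/2}\|u\|_\lambda\quad\text{on }\overline\D.
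\end{align}
\end{lemma}

\begin{proof}
Assume $\|u\|_\lambda=1$. Write $\ell=\ell_\lambda$, fix $\zeta_0\in\overline\D$, and put $\ell_0=\ell(\zeta_0)$. By H\"older's inequality,
\[
\int_{U_\lambda(z)}\ell\,|u|\,dA\leq C\lambda^{-1/2}\ell(z)^{3/2}.
\]
If $z,w\in\D$ and $|z-w|<\ell(w)/3$, then $w\in U_\lambda(z)$, and $\ell(z)$ is comparable to $\ell(w)$. Let $R\geq\ell_0/2$, so that $\ell\leq3R$ on $\D\cap B(\zeta_0,R)$. Multiply the last inequality by $\ell(z)^{-2}$, integrate over $z\in\D\cap B(\zeta_0,2R)$, and use Fubini's theorem. This gives
\begin{align}\label{eq-mass-u}
\int_{\D\cap B(\zeta_0,R)}\ell\,|u|\,dA\leq C\lambda^{-1/2}\int_{\D\cap B(\zeta_0,2R)}d^{-1/2}\,dA\leq C\lambda^{-1/2}R^{3/2}.
\end{align}

Write $u=u_1+u_2$, where $u_1$ is the restriction of $u$ to $\D\cap B(\zeta_0,\frac34\ell_0)$. This set is covered by a bounded number of sets $U_\lambda(z)$ with $\ell(z)\geq\ell_0/4$. Hence $\|u_1\|_{L^4}\leq C\lambda^{-1/2}\ell_0^{-1}$. The $L^4$ bound for $S$ and the first inequality in \eqref{eq-kernel} yield
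\[
\|Su_1\|_{L^4}\leq C\lambda^{-1/2}\ell_0^{-1},\qquad |Pu_1(\zeta_0)|\leq C\ell_0^{1/2}\|u_1\|_{L^4}\leq C(\lambda\ell_0)^{-1/2}.
\]

If $\zeta\in U_\lambda(\zeta_0)$ and $|w-\zeta_0|\geq\frac34\ell_0$, then $|\zeta-w|\geq|\zeta_0-w|/3$. Use the other two inequalities in \eqref{eq-kernel}, and sum \eqref{eq-mass-u} over dyadic annuli about $\zeta_0$. We obtain
\[
\sup_{U_\lambda(\zeta_0)}|Su_2|\leq C\lambda^{-1/2}\ell_0^{-3/2},\qquad |Pu_2(\zeta_0)|\leq C(\lambda\ell_0)^{-1/2}.
\]
Since $\lambda\ell_0=1+\lambda d(\zeta_0)$, both assertions follow.
\end{proof}

We enlarge $C_0$ so that it also bounds the norm of the Beurling transform on $L^4(\C,\C^m)$.

\section{From the Integrand to a Cauchy--Riemann System}\label{sec-system}

Fix integers $3\leq N\leq m$, and let $E=\C^N\times\{0\}\subset\C^m$. The case $E=\C^m$ gives Theorem \ref{thm-approx}. The case $E\neq\C^m$ gives the embedded examples.

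For $w\in E$, let $q_2(w)=\sum w_j^2$ and $q_3(w)=\sum w_j^3$. Define $K^0:E\to E$ by
\begin{align}
K^0_j(w)=q_2(w)^j\,\overline{q_2(w)}^{\,j-1}\,\overline{q_3(w)}\,|w|^{4(N-j)},\qquad j=1,\dots,N.
\end{align}
For $\xi\in\C^m$ with orthogonal projection $w$ on $E$, put
\begin{align}
K(\xi)=|w|^2K^0(w)-\langle K^0(w),w\rangle w .
\end{align}
Then $K$ is a real polynomial map with values in $E$, and it vanishes on $E^\perp$. With $s=2N+1$,
\begin{align}\label{eq-K}
\langle K(\xi),\xi\rangle=0,\qquad K(t\xi)=|t|^{2s}\,\bar t\,K(\xi)\quad\text{for }t\in\C.
\end{align}

To a pair $v_1,v_2\in\C^m$ associate $\xi=\frac12(v_1-iv_2)$ and $\eta=\frac12(v_1+iv_2)$. One computes
\begin{equation}\label{eq-xi-eta}
\begin{gathered}
|\xi|^2+|\eta|^2=\tfrac12(|v_1|^2+|v_2|^2),\qquad |\xi|^2-|\eta|^2=\omega(v_1,v_2),\\
4\langle\xi,\eta\rangle=|v_1|^2-|v_2|^2-2i\re\langle v_1,v_2\rangle .
\end{gathered}
\end{equation}
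For a real orthonormal pair $v_1,v_2$, we define
\begin{align}\label{eq-Phi}
\Phi_\epsilon(v_1\wedge v_2)^2=\bigl(|\xi|^2-|\eta|^2\bigr)^2+4\,|\eta-\epsilon K(\xi)|^2\,|\xi-\epsilon K(\eta)|^2 .
\end{align}

\begin{lemma}\label{lem-Phi}
Formula \eqref{eq-Phi} defines a deformation of area, and $\Phi_\epsilon\geq|\omega|$.
\end{lemma}

\begin{proof}
Rotating the pair $(v_1,v_2)$ replaces $(\xi,\eta)$ by $(t\xi,\bar t\eta)$ with $|t|=1$. Changing the sign of $v_2$ exchanges $\xi$ and $\eta$. By \eqref{eq-K}, the right side of \eqref{eq-Phi} is therefore an $O(2)$-invariant polynomial in $(v_1,v_2)$.

By the first fundamental theorem for the orthogonal group \cite{Weyl}, it is a polynomial in the entries of the real matrix $v_1v_1^T+v_2v_2^T$. For an orthonormal pair, this matrix equals $-\sigma^2$, where $\sigma=v_1v_2^T-v_2v_1^T$ represents $v_1\wedge v_2$. Thus $\Phi_\epsilon^2$ is an even polynomial in $\sigma$, and it is polynomial in $\epsilon$. Finally, \eqref{eq-xi-eta} gives $\Phi_0^2=(|\xi|^2+|\eta|^2)^2=1$ and $\Phi_\epsilon^2\geq\omega^2$.
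\end{proof}

For $z\geq0$, let $\alpha(z)\in(0,1]$ be the positive root of $\alpha(1+z\alpha^2)^s=1$. It is real-analytic in $z$, and $\alpha(0)=1$. Define
\begin{align}
H^\circ(\xi)=\frac{K(\xi)}{|\xi|^{2s}},\qquad
H(\xi)=\epsilon\,\alpha\Bigl(\epsilon^2\frac{|H^\circ(\xi)|^2}{|\xi|^2}\Bigr)H^\circ(\xi),
\end{align}
with $H^\circ(0)=H(0)=0$. Both maps take values in $E$ and are real-analytic away from $0$. For $t\in\C$ and $0<\epsilon\leq1$,
\begin{align}\label{eq-H}
H(t\xi)=\bar tH(\xi),\qquad \Lip H\leq C\epsilon,\qquad |H(\xi)-\epsilon H^\circ(\xi)|\leq C\epsilon^3|\xi| .
\end{align}
From now on, $\epsilon>0$ is so small that $\Lip H\leq1/(2C_0)$ and $\frac12\leq\Phi_\epsilon\leq2$.

A \emph{solution} is a map $f\in W^{1,4}_{\rm loc}(\D,\C^m)$ satisfying \eqref{eq-CR}. By \eqref{eq-H}, solutions are preserved by adding constants, by multiplying by real numbers, and by precomposing with holomorphic maps.

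\begin{lemma}\label{lem-reg}
Every solution $f$ belongs to $C^{1,1/2}_{\rm loc}$ and is real-analytic where $\partial f\neq0$. Locally uniform limits of solutions are solutions. If $B(z,2r)\Subset\D$, then
\begin{align}\label{eq-Cacc}
\int_{B(z,r)}|\nabla f|^2\,dA\leq C\sup_{B(z,2r)}|f|^2 .
\end{align}
\end{lemma}

\begin{proof}
The difference $v$ of two solutions satisfies $|\db v|\leq|\partial v|/(2C_0)$. For a cutoff function $\phi$, the bound on the Beurling transform gives
\[
\|\partial(\phi v)\|_{L^4}\leq C_0\|\db(\phi v)\|_{L^4}\leq\tfrac12\|\partial(\phi v)\|_{L^4}+C\bigl\||v||\nabla\phi|\bigr\|_{L^4}.
\]
Hence $\|\phi\nabla v\|_{L^4}\leq C\bigl\||v||\nabla\phi|\bigr\|_{L^4}$.

The choice $v=f$ gives \eqref{eq-Cacc}. Applied to differences $f_i-f_j$, the inequality shows that locally uniform convergence implies convergence in $W^{1,4}_{\rm loc}$. Applied to $f(\cdot+z)-f$, it shows that $f\in W^{2,4}_{\rm loc}\subset C^{1,1/2}_{\rm loc}$.

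Near a point with $\partial f\neq0$, the system \eqref{eq-CR} is analytic, and it is elliptic because $\Lip H<1$. So $f$ is smooth there by Schauder theory, and analytic by Morrey's theorem \cite{Morrey}.
\end{proof}

\begin{lemma}\label{lem-cal}
Every solution $f$ is weakly conformal. At points with $df\neq0$, it is an immersion whose oriented tangent plane satisfies $\Phi_\epsilon=\omega\geq\frac12$. Consequently $f$ is $\Phi_\epsilon$-minimizing.
\end{lemma}

\begin{proof}
Since $\langle\partial f,\db f\rangle=0$ by \eqref{eq-K}, conformality follows from \eqref{eq-xi-eta}. Consider a point with $df\neq0$, and let $\beta^2=|\partial f|^2+|\db f|^2$. The tangent plane has an orthonormal basis for which $(\xi,\eta)=(\partial f,\db f)/\beta$.

Put $z=\epsilon^2|H^\circ(\partial f)|^2/|\partial f|^2$ and $\alpha=\alpha(z)$. Then $\beta^2=|\partial f|^2(1+z\alpha^2)$, and therefore
\[
\epsilon K(\xi)=\frac{\epsilon H^\circ(\partial f)}{\beta(1+z\alpha^2)^s}=\frac{\epsilon\alpha H^\circ(\partial f)}{\beta}=\eta .
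\]
Since $|\eta|\leq\frac12|\xi|$, formula \eqref{eq-Phi} gives $\Phi_\epsilon=|\xi|^2-|\eta|^2=\omega\geq\frac12$. By the area formula, the currents $f_\#\cur{\{|\zeta|<r\}}$ are calibrated by $\omega$.
\end{proof}

Since $\omega$ is positive on all these tangent planes, sheets of $f$ cannot cancel. The mass of the image current thus equals the area of $f$, counted with multiplicity.

The next lemma corrects approximate solutions. It uses the usual contraction argument for Beltrami equations \cite{AIM}.

\begin{lemma}\label{lem-correct}
Let $F\in W^{1,4}(\D,\C^m)$, and suppose that $\db F$ takes values in $E$. Put $\mathcal D[F]=H(\partial F)-\db F$. For every $\lambda$, there is $u\in L^4(\D,E)$ such that $F+Pu$ is a solution and $\|u\|_\lambda\leq2\|\mathcal D[F]\|_\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-P}, the map $u\mapsto H(\partial F+Su)-\db F$ is a $\frac12$-contraction of $L^4(\D,E)$ for the norm $\|\cdot\|_\lambda$. It sends $0$ to $\mathcal D[F]$. Its fixed point has the required properties.
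\end{proof}

\section{Discs with Boundary in a Half-Space}\label{sec-discs}

This section contains the only use of the condition $N\geq3$ and of the particular form of $K^0$.

\begin{lemma}\label{lem-nondeg}
Let $\nu\in E$ be a unit vector and $X=\{w\in E:\langle w,\nu\rangle=0\}$. Then the function $w\mapsto\langle H^\circ(w),\nu\rangle$ is not antiholomorphic on $X\setminus\{0\}$.
\end{lemma}

\begin{proof}
On $X\setminus\{0\}$ this function equals $\langle K^0(w),\nu\rangle/|w|^{4N}$. Suppose that it is antiholomorphic. It is continuous at $0$ and homogeneous of degree one, so it equals $\overline{l(w)}$ for a complex linear form $l$ on $X$. Thus
\[
\sum_{j=1}^N\bar\nu_j\,q_2^j\,\bar q_2^{\,j-1}\,\bar q_3\,|w|^{4(N-j)}=\bar l\,|w|^{4N}
\]
in the ring of polynomials in $(w,\bar w)$ on $X$. Let $J$ be the largest index with $\nu_J\neq0$. Dividing by $|w|^{4(N-J)}$, we see that $|w|^2$ divides $q_2^J\bar q_2^{\,J-1}\bar q_3$.

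Since $\dim_\C X\geq2$, the quadratic form $|w|^2$ has rank at least four and is irreducible. It cannot divide a nonzero polynomial in $w$ alone or in $\bar w$ alone. Hence $q_2$ or $q_3$ vanishes identically on $X$. This is impossible, because both are irreducible for $N\geq3$ and so have no linear factor.
\end{proof}

\begin{theorem}\label{thm-disc}
There is $\epsilon_0>0$ such that the following holds for $0<\epsilon<\epsilon_0$. For every unit vector $\nu\in E$, there is a solution $h\in C^1(\overline\D,E)$ with
\begin{align}
h(0)=0,\qquad \re\langle h,\nu\rangle>0\quad\text{on }\partial\D .
\end{align}
\end{theorem}

\begin{proof}
By compactness, it suffices to find one $\epsilon_0$ for all $\nu$ near a given unit vector $\nu_0$.

By Lemma \ref{lem-nondeg}, there are $a,b\in E\cap\nu_0^\perp$ with $a\neq0$ such that
\[
\langle H^\circ(a+tb),\nu_0\rangle=A_0+A_1t+A_2\bar t+O(|t|^2),\qquad A_1\neq0,
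\]
as $t\to0$ in $\C$. It follows that
\[
\frac1\pi\int_\D\langle H^\circ(a+tb\zeta),\nu_0\rangle\,\frac{dA}{\zeta}=A_1t+O(|t|^2).
\]
After replacing $b$ by a suitable small complex multiple, we may therefore assume that
\[
I:=\re\frac1\pi\int_\D\langle H^\circ(a+b\zeta),\nu_0\rangle\,\frac{dA}{\zeta}>0.
\]

Let $a_\nu$ and $b_\nu$ be the orthogonal projections of $a$ and $b$ on $E\cap\nu^\perp$. Let $v_\nu$ be $P[H^\circ(a_\nu+b_\nu\zeta)]$ minus its value at $0$. It depends continuously on $\nu$ in $W^{1,4}(\D,E)$. By the Cauchy--Pompeiu formula, $\re\langle v_{\nu_0},\nu_0\rangle$ has mean value $I$ on $\partial\D$. By Fej\'er's theorem and continuity in $\nu$, there is a holomorphic polynomial $\phi$ with $\phi(0)=0$ such that
\[
\re\bigl(\langle v_\nu,\nu\rangle+\phi\bigr)>I/2\quad\text{on }\partial\D
\]
for all $\nu$ near $\nu_0$. None of these choices depends on $\epsilon$.

Now put
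\[
F=a_\nu\zeta+\tfrac12b_\nu\zeta^2+\epsilon(v_\nu+\phi\,\nu).
\]
Then $F(0)=0$, and $\re\langle F,\nu\rangle>\epsilon I/2$ on $\partial\D$. By \eqref{eq-H},
\[
|\mathcal D[F]|=\bigl|H\bigl(a_\nu+b_\nu\zeta+\epsilon(\partial v_\nu+\phi'\nu)\bigr)-\epsilon H^\circ(a_\nu+b_\nu\zeta)\bigr|\leq C\epsilon^2\bigl(1+|\partial v_\nu|\bigr).
\]
Apply Lemmas \ref{lem-correct} and \ref{lem-P} with $\lambda=1$. They give an $E$-valued solution $h=F+Pu-Pu(0)$ with $|h-F|\leq C\epsilon^2$, uniformly for $\nu$ near $\nu_0$. For small $\epsilon$, this $h$ satisfies the required inequality. Finally, replace $h(\zeta)$ by $h(r\zeta)$ with $r<1$ close to $1$. By Lemma \ref{lem-reg}, the new map is $C^1$ on $\overline\D$.
\end{proof}

We fix $\epsilon\in(0,\epsilon_0)$ for the rest of the paper, and constants may depend on it. By Theorem \ref{thm-disc}, compactness and scaling, we can choose solutions $h_1,\dots,h_L\in C^1(\overline\D,E)$, a smooth partition of unity $\phi_1,\dots,\phi_L$ on the unit sphere of $E$, and $c\in(0,1)$ such that
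\begin{align}\label{eq-family}
h_l(0)=0,\qquad |h_l|\leq1,\qquad \re\langle h_l,\nu\rangle\geq c\ \text{ on }\partial\D\ \text{ whenever }\phi_l(\nu)\neq0 .
\end{align}

\section{Approximation Theorems}\label{sec-approx}

We first attach one of the discs $h_l$ along the boundary of a given solution.

\begin{lemma}[Attaching a disc]\label{lem-attach}
There is a constant $C_1\geq1$ with the following property. For all $A\geq1$ and $\gamma\in(0,1)$, there is an integer $M=M(A,\gamma)\geq1$ such that the following holds.

Let $h\in\{h_1,\dots,h_L\}$, let $f\in W^{1,4}(\D,\C^m)$ be a solution, and let $\chi\in W^{1,4}(\D,\R)$. Suppose that, for some $\rho>0$ and some $\lambda$,
\[
|\chi|\leq\rho,\qquad[\chi]_\lambda\leq A\rho,\qquad[f]_\lambda\leq A\rho .
\]
Put $\mu=M\lambda$. Then there is a solution $\tilde f=f+\chi\,h(\zeta^\mu)+v$, with $v\in W^{1,4}(\D,E)$, such that
\begin{align}
|v|\leq\gamma\rho,\qquad|\tilde f-f|\leq C_1\rho\,(1+\lambda d)^{-1/2},\qquad[\tilde f]_\mu\leq C_1\rho .
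\end{align}
\end{lemma}

\begin{proof}
In this proof, $C$ is independent of $A,\gamma,M,\lambda$ and $\rho$. The map $\hat h(\zeta)=h(\zeta^\mu)$ is a solution. Since $h\in C^1(\overline\D)$ and $h(0)=0$,
\begin{align}\label{eq-decay}
|\hat h|+\mu^{-1}|\nabla\hat h|\leq C|\zeta|^{\mu-1}\leq Ce^{-\mu\ell_\mu}.
\end{align}

Let $F=f+\chi\hat h$. As $\chi$ is real, we have
\[
\db F=H(\partial f)+H(\chi\,\partial\hat h)+(\db\chi)\hat h,
\]
and this takes values in $E$. From $H(0)=0$ and $\Lip H\leq\frac12$ we get
\[
|H(a+b)-H(a)-H(b)|\leq\min\{|a|,|b|\}.
\]
Consequently,
\begin{align}\label{eq-defect}
|\mathcal D[F]|\leq|\partial f|^{1/2}\,|\chi\,\partial\hat h|^{1/2}+C|\nabla\chi|\,|\hat h| .
\end{align}

Fix $\zeta_0\in\overline\D$, and put $U=U_\mu(\zeta_0)$ and $t=\mu\ell_\mu(\zeta_0)\geq1$. Since $U\subset U_\lambda(\zeta_0)$,
\[
\|\nabla f\|_{L^4(U)}+\|\nabla\chi\|_{L^4(U)}\leq2A\rho\,M^{-1/2}\mu^{1/2}.
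\]
On $U$ we have $\mu\ell_\mu\geq t/2$. So \eqref{eq-decay} gives
\[
\sup_U|\hat h|\leq Ce^{-t/2},\qquad\|\chi\nabla\hat h\|_{L^4(U)}\leq C\rho\,\mu^{1/2}t^{1/2}e^{-t/2}.
\]
Insert these bounds in \eqref{eq-defect} and apply H\"older's inequality:
\[
\mu^{1/2}\ell_\mu(\zeta_0)\,\|\mathcal D[F]\|_{L^4(U)}\leq C\rho\bigl(A^{1/2}M^{-1/4}t^{5/4}e^{-t/4}+AM^{-1/2}te^{-t/2}\bigr).
\]
Thus $\|\mathcal D[F]\|_\mu\leq CAM^{-1/4}\rho$. The same bounds show that $[F]_\mu\leq C\rho+CAM^{-1/2}\rho$.

Let $v=Pu$ be the correction given by Lemma \ref{lem-correct} at the index $\mu$. By Lemma \ref{lem-P} and \eqref{eq-basic},
\[
|v|\leq CAM^{-1/4}\rho\,(1+\mu d)^{-1/2},\qquad[v]_\mu\leq CAM^{-1/4}\rho .
\]
Choose $M$ so large that $CAM^{-1/4}\leq\gamma$. Together with \eqref{eq-decay}, this proves all three estimates.
\end{proof}

Using all the discs $h_l$ in turn, we move the boundary of a solution closer to any target.

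\begin{lemma}[Moving the boundary]\label{lem-step}
Let $\theta=1-c^2/4$. There are an integer $\Lambda\geq4$ and a constant $C_2$ such that the following holds.

Let $f,G\in W^{1,4}(\D,\C^m)$, where $f$ is a solution and $G-f$ takes values in $E$. Suppose that
\[
[f]_\lambda\leq C_1\rho,\qquad[G]_\lambda\leq C_1\rho,\qquad|f-G|\leq\rho\ \text{ on }\partial\D .
\]
Then there is a solution $\tilde f$ with $\tilde f-f\in W^{1,4}(\D,E)$ such that
\begin{align}
|\tilde f-G|\leq\theta\rho\ \text{ on }\partial\D,\qquad
|\tilde f-f|\leq C_2\rho\,(1+\lambda d)^{-1/2},\qquad
[\tilde f]_{\Lambda\lambda}\leq\tfrac12C_1\rho .
\end{align}
\end{lemma}

\begin{proof}
Put $z=G-f$ and
\[
\chi_l=c\min\{|z|,\rho\}\,\phi_l(z/|z|),
\]
with $\chi_l=0$ where $z=0$. This is a Lipschitz function of $z$, with Lipschitz constant independent of $\rho$. Hence $|\chi_l|\leq\rho$ and $[\chi_l]_\lambda\leq A\rho$, for a fixed constant $A\geq C_1$.

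Take $\gamma=c^2/(4L)$ and $M=M(A,\gamma)$. Apply Lemma \ref{lem-attach} successively for $l=1,\dots,L$, with the disc $h_l$, the amplitude $\chi_l$ and the frequency $\mu_l=M^l\lambda$. The hypotheses persist at each stage, by the conclusion of the previous stage and by \eqref{eq-basic}. Let $\tilde f$ be the last solution obtained. The second and third assertions hold with $C_2=LC_1$ and $\Lambda=4M^L$.

On $\partial\D$ we have $|z|\leq\rho$. There, up to an error of size at most $L\gamma\rho=c^2\rho/4$,
\[
\tilde f-G=-z+c|z|\,b,\qquad b=\sum_l\phi_l(z/|z|)\,h_l(\zeta^{\mu_l}),
\]
where we take $b=0$ if $z=0$. By \eqref{eq-family}, $|b|\leq1$ and $\re\langle b,z\rangle\geq c|z|$. Therefore
\[
\bigl|-z+c|z|\,b\bigr|^2\leq(1-2c^2+c^2)|z|^2\leq(1-c^2/2)^2\rho^2 .
\]
This proves the first assertion.
\end{proof}

We now let the target move slowly along the radial paths of $g$.

\begin{theorem}\label{thm-general}
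Let $\iota:\C\to E^\perp$ be complex linear. Let $g:\R^2\to E$ and $\delta:\R^2\to(0,\infty)$ be continuous. Then there are a radial homeomorphism $\psi:\D\to\R^2$ and a map $u:\D\to E$ such that $f=\iota+u$ is a solution and
\begin{align}\label{eq-approx}
|u-g\circ\psi|<\delta\circ\psi .
\end{align}
If $g$ is $1$-Lipschitz and $\delta$ is constant, we may also require that
\begin{align}\label{eq-area}
\int_{\{|\psi|<R\}}|\nabla f|^2\,dA\leq e^{C(R+1)}\qquad\text{for all }R>0.
\end{align}
\end{theorem}

\begin{proof}
After approximating $g$ and halving $\delta$, we may assume that $g$ is locally Lipschitz. Let $\theta'=(1+\theta)/2$. Let $C_3$ be a constant depending only on $C_1$ and $C_2$, to be fixed in Step 2.

Choose $0=t_0<t_1<\cdots$ tending to infinity, and positive numbers $\rho_j$, such that
\begin{gather}
\theta'\rho_j\leq\rho_{j+1}\leq\rho_j,\qquad C_3\rho_j<\min_{|x|\leq t_{j+1}}\delta(x),\label{eq-rho}\\
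|g(t\vartheta)-g(t_j\vartheta)|\leq(\theta'-\theta)\rho_j\qquad\text{for }t_j\leq t\leq t_{j+1},\ |\vartheta|=1.\label{eq-osc}
\end{gather}
For example, take $\rho_j=(2C_3)^{-1}\min_{|x|\leq t_j+1}\delta(x)$ for a sufficiently fine, locally finite partition $\{t_j\}$.

Put $G_j(\zeta)=\iota(\zeta)+g(t_j\zeta)$. By \eqref{eq-basic}, we can choose integers $\lambda_j$ with
\begin{align}\label{eq-lambda}
\lambda_{j+1}\geq\Lambda\lambda_j,\qquad[G_j]_{\lambda_j}\leq C_1\rho_j .
\end{align}

\smallskip
{\it Step 1. The iteration.} We construct solutions $f_j=\iota+u_j$, with $u_j\in W^{1,4}(\D,E)$, such that
\[
[f_j]_{\lambda_j}\leq C_1\rho_j,\qquad|f_j-G_j|\leq\rho_j\ \text{ on }\partial\D .
\]
We start with $f_0=G_0=\iota+g(0)$, which is a solution because $H$ vanishes on $E^\perp$.

Given $f_j$, let $f_{j+1}$ be the solution provided by Lemma \ref{lem-step} for the target $G_j$. Since $\theta'\geq\frac12$, we have $[f_{j+1}]_{\lambda_{j+1}}\leq\frac12C_1\rho_j\leq C_1\rho_{j+1}$. By \eqref{eq-osc} and \eqref{eq-rho}, on $\partial\D$,
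\[
|f_{j+1}-G_{j+1}|\leq\theta\rho_j+(\theta'-\theta)\rho_j\leq\rho_{j+1}.
\]
This completes the induction. Moreover,
\begin{align}\label{eq-increment}
|u_{j+1}-u_j|\leq C_2\rho_j(1+\lambda_jd)^{-1/2}.
\end{align}
Hence $f_j$ converges locally uniformly in $\D$. By Lemma \ref{lem-reg}, the limit $f=\iota+u$ is a solution.

\smallskip
{\it Step 2. Proof of \eqref{eq-approx}.} Put $r_0=0$, and $r_j=1-1/\lambda_j$ for $j\geq1$. Let $\psi(r\vartheta)=t(r)\vartheta$, where $t$ is piecewise linear with $t(r_j)=t_j$.

Consider $\zeta=r\vartheta$ with $r_j\leq r\leq r_{j+1}$. Then $\lambda_id(\zeta)\geq4^{i-j-1}$ for $i>j$. So \eqref{eq-increment} gives
\[
|u(\zeta)-u_j(\zeta)|\leq3C_2\rho_j .
\]
If $j\geq1$, then $|\zeta-\vartheta|\leq1/\lambda_j$, and \eqref{eq-Morrey} gives
\[
|u_j(\zeta)-u_j(\vartheta)|\leq CC_1\rho_j .
\]
For $j=0$ this also holds, as $u_0$ is constant. Finally, $|u_j(\vartheta)-g(t_j\vartheta)|\leq\rho_j$ by Step 1, and $|g(t_j\vartheta)-g(\psi(\zeta))|\leq\rho_j$ by \eqref{eq-osc}. With $C_3=3C_2+CC_1+2$, these inequalities and \eqref{eq-rho} yield \eqref{eq-approx}.

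\smallskip
{\it Step 3. Proof of \eqref{eq-area}.} Let $g$ be $1$-Lipschitz and $\delta$ constant. We take $\rho_j=\rho:=\delta/(2C_3)$ and $t_j=j(\theta'-\theta)\rho$. By \eqref{eq-basic}, $[G_j]_\lambda\leq C(1+j)\lambda^{-1/2}$. Hence \eqref{eq-lambda} holds with $\lambda_j=\lambda_0\Lambda^j$, provided $\lambda_0$ is large.

Given $R>0$, let $j\geq1$ be the first index with $t_j\geq R$. Then $\lambda_j\leq e^{C(R+1)}$, and $\{|\psi|<R\}\subset\{|\zeta|<r_j\}$. The latter disc is covered by $C\lambda_j^2$ discs of radius $1/(4\lambda_j)$ whose doubles lie in $\{|\zeta|<r_{j+1}\}$. On that set, $|f-g(0)|\leq C(R+1)$ by \eqref{eq-approx}. Applying \eqref{eq-Cacc} to $f-g(0)$ on each small disc and summing gives \eqref{eq-area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Take $E=\C^m$ and $\iota=0$ in Theorem \ref{thm-general}, and apply Lemmas \ref{lem-Phi}, \ref{lem-reg} and \ref{lem-cal}.
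\end{proof}

\begin{remark}\label{rem-embed}
If $\iota\neq0$, then $f=\iota+u$ is a graph over $\iota(\D)$, and $\partial f$ never vanishes. In that case $f$ is a real-analytic embedding.
\end{remark}

\section{Mass Growth in a Slab}\label{sec-mass}

Part (1) of the next lemma is the estimate of Jiang and Xie \cite[Lemma 3.1]{JX1}, written for a general integrand; see also \cite{Lin,JX2}. Part (2) comes from the same slicing argument.

\begin{lemma}\label{lem-squash}
Let $\frac12\leq\Phi\leq2$. Let $T$ be a $\Phi$-minimizing locally integral current supported in $\{|y|\leq\delta\}$. Suppose that $(\partial T)\res\Cyl_R=0$ and $\p_\#(T\res\Cyl_R)=Q\cur{D_R}$. Put $V(r)=\M(T\res\Cyl_r)$, and let $0<r<R$.
\begin{enumerate}
\item We have $V(r)\leq e^{-(R-r)/(4\delta)}V(R)+C(n)|Q|(r+\delta)^n$.
\item Suppose that $T$ is calibrated by a constant form $\Omega$ of comass at most one that vanishes on $\R^n\times\{0\}$. Then $V(R)\geq e^{(R-r)/(2\delta)}V(r)$.
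\end{enumerate}
\end{lemma}

\begin{proof}
For almost every $t<R$, the current $T_t=T\res\Cyl_t$ is integral and $\M(\partial T_t)\leq V'(t)$. Sweep $\partial T_t$ along the homotopy $(x,y)\mapsto(x,\beta y)$, $0\leq\beta\leq1$. This gives an integral current $W_t$ with
\[
\M(W_t)\leq\delta V'(t),\qquad\partial\bigl(Q\cur{D_t}+W_t\bigr)=\partial T_t .
\]

By minimality, $V(t)\leq4|Q|\,|D_t|+4\delta V'(t)$. Multiply by $e^{-t/(4\delta)}$ and integrate over $(r,R)$. Since $V$ is nondecreasing, this gives (1).

In case (2),
\[
\tfrac12V(t)\leq\mathbf\Phi(T_t)=T_t(\Omega)=W_t(\Omega)\leq\delta V'(t),
\]
and the assertion follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-slab}]
Let $N=3$. If $k\in\{4,5\}$, take $m=3$ and $\iota=0$. If $k\geq6$, take $m=4$ and $\iota(\zeta)=(0,0,0,\zeta/2)$. Write
\[
\R^{n+k}=\C^m\times\R^{n-2}\times\R^{k+2-2m}.
\]
The role of $\R^n\times\{0\}$ is played by $\R^2\times\R^{n-2}\times\{0\}$, where $\R^2$ is the real span of the first two standard basis vectors of $E$. The form $\omega$ vanishes on this $\R^2$.

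First, we extend the integrand to $n$-planes. Let $\mathbf e$ be the unit $(n-2)$-vector orienting $\R^{n-2}$. For an $n$-vector $\tau$, let $\sigma(\tau)\wedge\mathbf e$ be its orthogonal projection on $\Lambda_2\R^{2m}\wedge\mathbf e$. If $\tau$ is simple and of unit length, then $\sigma(\tau)$ is simple and $|\sigma(\tau)|\leq1$.

By Lemma \ref{lem-Phi}, $\Phi_\epsilon^2=1+\epsilon\pi_\epsilon$ on unit simple $2$-vectors. After multiplying its terms by powers of $|\sigma|^2$, we may assume that $\pi_\epsilon$ is homogeneous of some degree $2a>0$. Define a deformation of area in $\R^{n+k}$, and a constant form of comass one, by
\[
\Psi_\epsilon(\tau)^2=1+\epsilon\pi_\epsilon(\sigma(\tau)),\qquad\Omega(\tau)=\omega(\sigma(\tau)).
\]
Let $\tau$ be a unit simple $n$-vector with $\sigma=\sigma(\tau)\neq0$, and put $\hat\sigma=\sigma/|\sigma|$. Then
\[
\Psi_\epsilon(\tau)^2=1-|\sigma|^{2a}+|\sigma|^{2a}\,\Phi_\epsilon(\hat\sigma)^2\geq\omega(\hat\sigma)^2\geq\Omega(\tau)^2 .
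\]
Hence $\Omega\leq\Psi_\epsilon$, with equality at $\sigma\wedge\mathbf e$ whenever $\sigma$ is a unit simple $2$-vector with $\Phi_\epsilon(\sigma)=\omega(\sigma)$. Also $\frac12\leq\Psi_\epsilon\leq2$. We prove the theorem for $\Psi_\epsilon$.

Next, apply Theorem \ref{thm-general} with $g$ the inclusion $\R^2\subset E$ and $\delta\equiv\frac12$. The resulting solution $f$ satisfies $|f-g\circ\psi|<1$, so it is proper. Put
\[
T=f_\#\cur\D\times\cur{\R^{n-2}}\times\cur{0}.
\]
Then $\partial T=0$ and $\supp T\subset\{|y|\leq1\}$. By Lemma \ref{lem-cal}, $T$ is calibrated by $\Omega$, and so it is $\Psi_\epsilon$-minimizing. The projection of $f$ to $\R^2$ is properly homotopic to the orientation-preserving homeomorphism $\psi$. Hence $\p_\#T=\cur{\R^n}$.

In particular, $\M(T\res\Cyl_1)\geq|D_1|$. The lower bound in \eqref{eq-growth} now follows from Lemma \ref{lem-squash}(2). For the upper bound, note that only points with $|\psi|<R+1$ contribute to $T\res\Cyl_R$. So \eqref{eq-area} gives
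\[
\M(T\res\Cyl_R)\leq CR^{n-2}e^{C(R+2)}.
\]
The assertion for $k\geq6$ follows from Remark \ref{rem-embed}.
\end{proof}

\begin{remark}\label{rem-indec}
Let $k\geq6$, let $\Sigma=\supp T$, and let $R>4$ be such that $\Sigma$ is transverse to $\partial\Cyl_R$. The set
\[
\{(\zeta,z)\in\D\times\R^{n-2}:|\psi(\zeta)|^2+|z|^2<(R-1)^2\}
\]
is connected. Its image in $\Sigma$ lies in $\Cyl_R$ and contains $\Sigma\cap\Cyl_{R-2}$. So a single component $\Sigma_0$ of $\Sigma\cap\Cyl_R$ contains $\Sigma\cap\Cyl_{R-2}$. By the constancy theorem \cite[4.1.7 and 4.1.31]{Federer}, $\p_\#\cur{\Sigma_0}=\cur{D_R}$ and $\cur{\Sigma_0}$ is indecomposable. It has the same mass as $T$ in $\Cyl_{R/2}$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
We use Theorem \ref{thm-general} with $N=3$. We take $m=3$ in (1), and $m=4$ in (2) and (3).

(1) Take $\iota=0$, $g(x)=e^{-|x|}a$ with $|a|=2$, and $\delta(x)=e^{-|x|}$. Then
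\[
e^{-|\psi|}<|f|<3e^{-|\psi|}.
\]
So $f$ is a bounded, nonconstant, proper map into $\R^6\setminus\{0\}$. The current $f_\#\cur\D$ is calibrated and has no boundary in $\R^6\setminus\{0\}$.

Suppose that its mass is finite. Then $f\in W^{1,2}(\D)$. Since $f\to0$ at $\partial\D$, we have $f\in W^{1,2}_0(\D)$, and therefore $\int_\D f^*\omega=0$. But Lemma \ref{lem-cal} gives $f^*\omega\geq\frac14|\nabla f|^2\,dA$. So $f$ is constant, a contradiction.

(2) Take $\iota(\zeta)=(0,0,0,\zeta)$, $g(x)=e^{-|x|}a$ with $a\in E$ arbitrary, and $\delta(x)=e^{-|x|}$. Then $u\to0$ at $\partial\D$ and $|u(0)-a|<1$. The graph of $u$ is parametrized by $f$. It is minimizing by Lemma \ref{lem-cal} and real-analytic by Remark \ref{rem-embed}.

(3) Take $\iota(\zeta)=(0,0,0,\zeta/2)$, $\delta\equiv\frac12$, and $g(x)=|x|a$, where $a$ is a unit vector in the plane $\R^2\subset E$ used above. Then $\Sigma=f(\D)$ is a properly embedded real-analytic minimizing disc. Its Hausdorff distance from the half-line $\Gamma=[0,\infty)a$ is at most $1$. Its projection to $\R^2$ is not surjective, so it has multiplicity $Q=0$.

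By the lower density bound for minimizers \cite[5.1.6]{Federer}, there is $c_0>0$ with $\operatorname{Area}(\Sigma\cap B(z,2))\geq c_0$ for all $z\in\Gamma$. Apply Lemma \ref{lem-squash}(2) in cylinders centered at $z$. This gives
\[
\operatorname{Area}\bigl(\Sigma\cap B(z,R+1)\bigr)\geq c_0e^{(R-2)/2}\qquad\text{for }z\in\Gamma,\ R\geq2.
\]
So the areas of $\Sigma_j=j^{-1}\Sigma$ tend to infinity in every ball centered on $\Gamma$. Since $\Sigma_j$ lies within distance $1/j$ of $\Gamma$, the blow-up set is exactly $\Gamma$.
\end{proof}

\end{document}
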